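\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\let\f=\mathfrak
\let\s=\mathcal
\let\wt=\widetilde

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{Reality of opers with nontrivial monodromy for all simple groups}
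\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove, for every simple group, that an oper on a real curve with real points is real as soon as its singularities are real and apparent and its monodromy descends to the quotient of the curve by complex conjugation. The monodromy then lies in the split real form. The proof approximates the oper by opers on the projective line, and it rests on a stability estimate for the higher Gaudin Hamiltonians which depends only logarithmically on the number of sites.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Eremenko and Gabrielov \cite{EG} proved that a rational function with only real critical points becomes real after composition with a M\"obius transformation. Some years later, Mukhin, Tarasov and Varchenko \cite{MTV} brought in a quite different tool, the self-adjointness of the Gaudin Hamiltonians, and proved the full conjecture of B. and M. Shapiro on rational curves in $\PP^n$. In the language of opers, their theorem says that a $\PGL_{n+1}$-oper on $\PP^1$ with trivial monodromy and real regular singular points is real. We take their method as our starting point and extend the theorem in three directions at once:
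\begin{itemize}
\item to opers with nontrivial monodromy, subject to a condition which is topological and does not involve any real structure on the group,
\item to every simple group $G$, including the types $D$, $E$ and $F$,
\item to real curves of any genus, dividing or not, provided they have a real point.
\end{itemize}
Some condition on the monodromy is needed, since in positive genus the opers without singular points form a complex affine space of positive dimension. For a curve $X$ of genus $g$ with real structure $\sigma$, our condition is that the monodromy factors through $\pi_1(X/\sigma)$, which is a free group of rank $g$.

In genus zero, a version for arbitrary simple Lie algebras was conjectured in \cite{MTV} and proved there for types $A$, $B$ and $C$. For general $G$, the genus zero case of our theorem follows from the work of Feigin, Frenkel and Rybnikov \cite{FFRy, Ry2}. A topological proof in type $A$ was given by Levinson and Purbhoo \cite{LP}.

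In positive genus, the case $G=\PGL_2$ with trivial monodromy is the total reality conjecture of Ekedahl, Shapiro and Shapiro \cite{ESS}. It is proved for degree at most $4$ in \cite{DEISS}, and \cite{TR} obtains further restrictions and lists genus $1$ and degree $5$ as the smallest remaining case.

Nontrivial monodromy enters through the analytic Langlands correspondence for real curves, cf. Gaiotto--Witten \cite{GW} and Etingof--Frenkel--Kazhdan \cite{EFK}. There, opers whose monodromy is compatible with $\sigma$ are expected to label the joint spectrum of commuting self-adjoint operators, and hence to be real. The Gaudin model is the instance given by genus zero and the compact real form. See also Faltings \cite{Fa} for projective structures with real monodromy. We do not know of an earlier proof of such a reality statement for general $G$ in positive genus.

We do not construct a Hilbert space attached to $X$. Instead we lift the oper to a Schottky cover of $X$. This is the complement in $\PP^1$ of a thin subset of $\RR$, and it consists of genus zero pieces glued along a tree. We truncate the tree at depth $n$ and cap off the ends to get an oper on $\PP^1$. It has exponentially many non-real singular points, but the sum of their distances from $\RR$ is exponentially small. The main new ingredient is Theorem~\ref{Stability}, which says that such an oper is nearly real.

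As a simple example, let $q$ be real with $0<|q|<1$, and let $f$ be a non-constant meromorphic function on $\CC^*$ with $f(qz)=af(z)$ for some $a\in\CC^*$. If all critical points of $f$ are real, then our theorem says that $f$ maps $\RR^*$ into a circle, and that $a$ is real or has modulus one. See Example~\ref{GenusOne}.

\subsection{Statement of the main result}
Let $G$ be a complex simple group of adjoint type, and let $G(\RR)$ be the group of real points of its split form. A real curve $(X,\sigma)$ is a compact connected Riemann surface with an anti-holomorphic involution, and its real points are the fixed points of $\sigma$. We call an oper with apparent singularities a branched oper, and we call the singularities branch points, cf. \S\ref{Opers}.

\begin{thm}\label{MainIntro}
Let $(X,\sigma)$ be a real curve with a real point, and let $\chi$ be a branched $G$-oper on $X$ with monodromy $\rho$. Assume that
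\begin{enumerate}
\item every branch point of $\chi$ is real, and
\item $\rho$ factors through $\pi_1(X)\to\pi_1(X/\sigma)$.
\end{enumerate}
Then $\chi$ is real, and $\rho$ is conjugate to a representation with values in $G(\RR)$.
\end{thm}
\begin{proof}
Combine Theorem~\ref{MainThm} and Corollary~\ref{RealMonodromy}.
\end{proof}

Condition (2) can be relaxed. Let $\pi_1^{\sigma}(X)$ be the group of all lifts of the identity and of $\sigma$ to the universal cover of $X$. It contains $\pi_1(X)$ with index two. Each oval (i.e., each component of the real locus) determines a conjugacy class of reflections in $\pi_1^\sigma(X)$.

\begin{thm}\label{MainExtended}
Let $\chi$ be a branched $G$-oper on $(X,\sigma)$ whose monodromy extends to a homomorphism $\pi_1^\sigma(X)\to G$. Call an oval plain if its reflections lie in the kernel. If there is at least one plain oval and every branch point lies on a plain oval, then $\chi$ is real.
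\end{thm}

We prove this in \S\ref{GeneralBoundary}.

\begin{rmk}
The argument needs a plain oval. In particular, we prove nothing about curves without real points.
\end{rmk}

\subsection{Notation}
Let $\f g$ be the Lie algebra of $G$, with rank $\ell$, simple roots $\alpha_i$ and Chevalley generators $e_i,f_i,h_i$. Let $B$ be the standard Borel subgroup, $H$ the maximal torus and $N_-$ the opposite unipotent subgroup, with Lie algebras $\f b$, $\f h$ and $\f n_-$. We write $\f g_{-m}$ for the span of the root vectors of height $-m$, and $\check\varrho$ for the half-sum of the positive coroots. We fix a norm $|\cdot|$ on coweights which is invariant under the Weyl group. A bar on $G$ or $G/B$ denotes conjugation with respect to the split form. The letters $C$ and $c$ denote positive constants which may change from line to line.

\section{Branched opers}\label{Opers}

Our references for opers are \cite{DS, BD, Fr}. It will be convenient to work with developing maps.

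\begin{dfn}
A {\bf Frenet curve} on a connected Riemann surface is a holomorphic map $F$ to $G/B$ with the following property. For every local coordinate $z$ and local holomorphic lift $g$ of $F$ to $G$,
\begin{equation}\label{Frenet}
g^{-1}g'=\sum_{i=1}^{\ell}\phi_if_i+b,
\end{equation}
where $b$ has values in $\f b$ and none of the functions $\phi_i$ vanishes identically. The {\bf weight} of $F$ at a point $p$ is the dominant coweight $\lambda_p$ with $\langle\alpha_i,\lambda_p\rangle=\ord_p\phi_i$. We call $p$ a {\bf branch point} if $\lambda_p\neq0$.

A {\bf branched oper} on $X$ is a Frenet curve on the universal cover of $X$ which is equivariant for a homomorphism $\rho:\pi_1(X)\to G$, taken up to translation by $G$. We call $\rho$ the {\bf monodromy}.
\end{dfn}

For $G=\PGL_2$, a Frenet curve is a non-constant meromorphic function, and its branch points are its critical points.

Complete $p_{-1}:=\sum_if_i$ to a principal $\f{sl}_2$-triple $(p_{-1},2\check\varrho,p_1)$, and let $p_1,\ldots,p_\ell$ be a real homogeneous basis of the centralizer of $p_1$. By \cite{DS} (cf. \cite[\S4.2]{Fr}), given a coordinate $z$ near an unbranched point, $F$ has a unique lift $g$ in the {\bf canonical form}
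\begin{equation}\label{Canonical}
g^{-1}g'=p_{-1}+\sum_{l=1}^{\ell}w_l(z)p_l .
\end{equation}
The germs of the $w_l$ thus determine $F$ up to translation. By uniqueness of the lift, no nontrivial element of $G$ fixes the map $F$.

A branched oper on $(X,\sigma)$ is called {\bf real} if it is unchanged by pulling back along $\sigma$ and conjugating in $G/B$. Let $z$ be a coordinate near an unbranched real point, with $z\circ\sigma=\bar z$. By the identity theorem, the oper is real if and only if all the $w_l$ are real on some real interval. In this case, solving \eqref{Canonical} with initial value $1$ at a real point gives a translate of $F$ with $F(\bar z)=\overline{F(z)}$.

Now suppose that $F$ meets the big cell $N_-B/B$. Then $F=\nu B$ for a unique meromorphic map $\nu$ to $N_-$, and
\begin{equation}\label{Miura}
\nu^{-1}\nu'=\sum_iu_if_i
\end{equation}
for nonzero meromorphic functions $u_i$. Conversely, any such $\nu$ defines a Frenet curve, since $G/B$ is projective. The $w_l$ are universal differential polynomials in the $u_i'/u_i$ with real coefficients. This is the Miura transformation.

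\begin{lem}\label{Weights}
Define a coweight $\mu$ by $\langle\alpha_i,\mu\rangle=\ord_p(u_i\,dz)$. Then $\lambda_p+\check\varrho$ lies in the Weyl group orbit of $\mu+\check\varrho$. In particular, $\lambda_p$ depends only on these orders, and $|\lambda_p|\leq C\sum_i|\ord_p(u_i\,dz)|$.
\end{lem}
\begin{proof}
We may take $z(p)=0$. Gauge \eqref{Frenet} by the $H$-valued function $h$ with $\alpha_i(h)=z\phi_i$, and gauge \eqref{Miura} by the one with $\alpha_i(h)=zu_i$. Each becomes $z^{-1}(p_{-1}+b_0(z))$ with $b_0$ holomorphic and $\f b$-valued. The $\f h$-component of $b_0(0)$ is $-\lambda_p-\check\varrho$ in the first case and $-\mu-\check\varrho$ in the second. The Weyl group orbit of this component is the residue of an oper with a regular singularity, and it does not depend on the gauge (cf. \cite{BD} or \cite[Ch.~9]{Fr}). The last claim follows because $\mu=0$ gives $\lambda_p=0$, and always $|\lambda_p|\leq|\mu|+2|\check\varrho|$.
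\end{proof}

\section{Gaudin Hamiltonians}\label{Gaudin}

\subsection{The spectrum}
Let $\check{\f g}$ be the Langlands dual Lie algebra, with Cartan subalgebra $\check{\f h}$, and set $\s U:=U(t^{-1}\check{\f g}[t^{-1}])$. Let $\dagger$ be the anti-linear anti-automorphism of $\check{\f g}$ which exchanges the Chevalley generators $\check e_i$ and $\check f_i$ and fixes the $\check h_i$. We extend it to $\s U$ by $(Yt^{-m})^\dagger=Y^\dagger t^{-m}$. Fix a basis $(Y_a)$ of $\check{\f g}$ which is orthonormal for the Killing form and has $Y_a^\dagger=Y_a$.

A dominant coweight $\lambda$ of $G$ is the highest weight of an irreducible $\check{\f g}$-module $V_\lambda$. This module has a Hermitian inner product for which $\dagger$ is the adjoint, and $Y_a$ acts with operator norm at most $C|\lambda|$.

Given distinct points $z_k\in\CC$ and dominant coweights $\lambda_k$, set $E:=\bigotimes_kV_{\lambda_k}$. We write $S\mapsto S(z)$ for the action of $\s U$ on $E$ defined by
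\[
Yt^{-m}\mapsto\sum_k\frac{Y^{(k)}}{(z_k-z)^m}=\frac{1}{(m-1)!}\,\partial_z^{m-1}J_Y(z),\qquad J_Y(z):=\sum_k\frac{Y^{(k)}}{z_k-z},
\]
where $Y^{(k)}$ acts on the $k$-th factor. We abbreviate $J_a:=J_{Y_a}$. The next theorem collects what we use about the Gaudin model. Sign conventions vary in the literature, but they play no role below.

\begin{thm}[Feigin, Frenkel, Reshetikhin, Rybnikov]\label{Spectrum}
There are elements $S_1,\ldots,S_\ell\in\s U$ with the following properties.
\begin{enumerate}
\item $S_1$ is a nonzero real multiple of $\sum_a(Y_at^{-1})^2$, and every $S_l$ lies in the centralizer $\f z$ of $S_1$ in $\s U$.
\item $\f z$ commutes with $\check{\f h}$. The Harish-Chandra projection $\s U^{\check{\f h}}\to U(t^{-1}\check{\f h}[t^{-1}])$ is injective on $\f z$, and it takes each $S_l$ to a polynomial in the $\check h_it^{-m}$ with real coefficients.
\item Consider a Frenet curve $\PP^1\to G/B$ which is unbranched outside the $z_k$ and has weight $\lambda_k$ at $z_k$. Let $w_l$ be its coefficients in \eqref{Canonical}. Then there is a nonzero $v\in E$ with $S_l(z)v=w_l(z)v$ for all $l$ and $z$.
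\end{enumerate}
\end{thm}

Here $\f z$ is the Feigin--Frenkel center \cite{FF}, which equals the centralizer of $S_1$ by \cite{Ry1}. The polynomials in (2) are those of the Miura transformation, cf. \cite[Ch.~8]{Fr}. The operators $S_l(z)$ were introduced in \cite{FFRe}. Part (3) is one direction of the main result of \cite{Ry2}, a bijection between joint eigenvalues and monodromy-free opers. It is important for us that this holds for all distinct complex $z_k$.

\begin{lem}\label{Hermitian}
$S_l^\dagger=S_l$.
\end{lem}
\begin{proof}
Since $S_1^\dagger=S_1$, the involution $\dagger$ preserves $\f z$. It reverses products and exchanges raising and lowering operators, so it commutes with the Harish-Chandra projection. Now apply Theorem~\ref{Spectrum}(2).
\end{proof}

\subsection{Nearly real branch points}
If all $z_k$ are real, then $S_l(x)$ is self-adjoint for real $x$, and so $w_l(x)$ is real. This is the argument of \cite{MTV}. We need the following quantitative version.

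\begin{thm}\label{Stability}
Fix a compact interval $I\subset\RR$ of positive length, an open neighborhood $U$ of $I$ in $\CC$, and $K_0>0$. There are constants $C$ and $A$ with the following property. Consider a Frenet curve $\PP^1\to G/B$ with branch points $z_k\in\CC\setminus U$ and weights $\lambda_k$, and set
\[
\Lambda:=3+\sum_k|\lambda_k|,\qquad \varepsilon:=\sum_k|\lambda_k|\,|\im z_k|.
\]
If $\varepsilon\leq1$ and $|w_1|\leq K_0$ on $I$, then
\[
|\im w_l(x)|\leq C\varepsilon(\log\Lambda)^A\qquad\text{for all }x\in I\text{ and all }l.
\]
\end{thm}

For the rest of this section, constants depend only on $G$, $I$, $U$, $K_0$, and on the lengths and orders of the products and derivatives in question. Set $L:=\log\Lambda\geq1$, and let $v$ be a unit vector as in Theorem~\ref{Spectrum}(3). We use a superscript $\sharp$ for operators formed with the points $\bar z_k$ in place of the $z_k$. For $x\in I$ we have
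\begin{equation}\label{Defect}
\big(\partial^dJ_a(x)\big)^\dagger=\partial^dJ^\sharp_a(x),\qquad \big\|\partial^dJ_a^\sharp(x)-\partial^dJ_a(x)\big\|\leq C\varepsilon .
\end{equation}
Indeed, $|y^{-m}-\bar y^{-m}|\leq2m|\im y|\,|y|^{-m-1}$, and $|z_k-x|$ is bounded below.

The operators $J_a(x)$ may have norm comparable to $\Lambda$, which is far too large for our purposes. The next lemma shows that they are much smaller on $v$. The idea of controlling all monomials by a sum of squares goes back to Nelson \cite{Ne}.

\begin{lem}\label{Moments}
For $x_1,\ldots,x_m\in I$ and $d_1,\ldots,d_m\geq0$,
\[
\big\|\partial^{d_1}J_{a_1}(x_1)\cdots\partial^{d_m}J_{a_m}(x_m)\,v\big\|\leq CL^{2(m+d_1+\cdots+d_m)}.
\]
\end{lem}
\begin{proof}
Let $M_m$ be the maximum of $1$ and of all the norms $\|J_{a_1}(x_1)\cdots J_{a_m}(x_m)v\|$ with $x_1,\ldots,x_m\in I$. These vectors depend holomorphically on $(x_1,\ldots,x_m)$, and they are bounded by $C\Lambda^m$ on a fixed complex neighborhood of $I^m$. Lemma~\ref{Markov} therefore gives
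\begin{equation}\label{Derivatives}
\big\|\partial^{d_1}J_{a_1}(x_1)\cdots\partial^{d_m}J_{a_m}(x_m)\,v\big\|\leq CL^{2(d_1+\cdots+d_m)}M_m .
\end{equation}
Since $M_0=1$, it suffices to show that $M_{m+1}\leq CL^2M_m$.

Let $T(x):=\sum_aJ_a(x)^2$, so that $T(x)v$ is a bounded multiple of $v$ for $x\in I$. Let $v':=J_{a_1}(x_1)\cdots J_{a_m}(x_m)v$. For $x,y\in I$ we have
\[
[J_Y(x),J_{Y'}(y)]=\frac{J_{[Y,Y']}(x)-J_{[Y,Y']}(y)}{x-y}=\int_0^1(\partial J_{[Y,Y']})(y+s(x-y))\,ds .
\]
Now move $T(x)$ to the right in $T(x)v'$. Each commutator contributes a bounded number of averages of products of $m+1$ operators $J$ applied to $v$, with one factor differentiated once. So \eqref{Derivatives} gives
\[
\|T(x)v'\|\leq CM_m+CL^2M_{m+1}.
\]
On the other hand, by \eqref{Defect},
\[
\sum_a\|J_a(x)v'\|^2=\langle T(x)v',v'\rangle+\sum_a\big\langle(J_a^\sharp(x)-J_a(x))J_a(x)v',v'\big\rangle ,
\]
and the last sum has modulus at most $C\varepsilon M_{m+1}M_m$. Hence $M_{m+1}^2\leq CM_m^2+CL^2M_mM_{m+1}$, which implies the claim.
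\end{proof}

\begin{proof}[Proof of Theorem~\ref{Stability}]
By Lemma~\ref{Hermitian}, $S_l(x)^\dagger=S_l^\sharp(x)$ for $x\in I$. Therefore
\[
2|\im w_l(x)|=\big|\big\langle(S_l^\sharp(x)-S_l(x))v,v\big\rangle\big| .
\]
The operator $S_l(x)$ is a fixed linear combination of products $R_1\cdots R_m$, where each $R_j$ has the form $\partial^dJ_a(x)$. Telescoping, and using $(R_j^\sharp)^\dagger=R_j$, we find
\[
\big\langle(R_1^\sharp\cdots R_m^\sharp-R_1\cdots R_m)v,v\big\rangle=\sum_{j=1}^m\big\langle(R_j^\sharp-R_j)R_{j+1}\cdots R_mv,\;R_{j-1}\cdots R_1v\big\rangle .
\]
By \eqref{Defect} and Lemma~\ref{Moments}, each term has modulus at most $C\varepsilon L^A$.
\end{proof}

\section{Proof of the reality theorem}\label{Proof}

Fix $(X,\sigma)$ and $\chi$ satisfying the assumptions of Theorem~\ref{MainIntro}. Until Theorem~\ref{MainThm}, we assume that $X$ has genus $g\geq1$. Constants may now depend on these data, but never on the group elements $\gamma$ or the integer $n$ which appear below.

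\subsection{Real curves $\to$ planar domains}\label{Schottky}

We recall the real Schottky uniformization, cf. \cite{Si}. The quotient $X/\sigma$ is a compact bordered surface, possibly non-orientable, of Euler characteristic $1-g$. Its interior has a complete conformal hyperbolic metric whose ends are funnels. It is thus the quotient of the upper half-plane by a subgroup $\Gamma\subset\PGL_2(\RR)$ acting freely, where elements of negative determinant act by $z\mapsto\gamma(\bar z)$.

Cut the surface into a disc along $g$ disjoint complete geodesics with distinct endpoints. A lift of this disc is bounded by $2g$ half-circles with disjoint closures, paired by free generators of $\Gamma$. Now let $\Gamma$ act on $\PP^1$ by M\"obius transformations, with domain of discontinuity $\Omega$. Then $X=\Omega/\Gamma$, the involution $\sigma$ is induced by $z\mapsto\bar z$, and the real points of $X$ have preimage $\Omega\cap\PP^1(\RR)$.

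Let $\Sigma$ be the set of generators and their inverses. After a real change of coordinate, we have disjoint closed discs $D_s\subset\CC$ for $s\in\Sigma$, centered on $\RR$, such that $s$ maps the complement of $D_{s^{-1}}$ onto the interior of $D_s$. The complement $\s F\subset\PP^1$ of their interiors is a fundamental domain. We may assume that $\infty$ does not lie over a branch point of $\chi$.

We identify elements of $\Gamma$ with reduced words, and we write $|\gamma|$ for the length. For a reduced word $\gamma=\beta s$ with $s\in\Sigma$, set $D_\gamma:=\beta(D_s)$. This is a disc with center $c_\gamma\in\RR$ and radius $r_\gamma$. It contains $\gamma\s F$ and the discs of all words which begin with $\gamma$. The following estimates are classical, cf. \cite{Bu}.

\begin{lem}\label{Discs}
There are $\theta<1$ and $\kappa>0$ such that the following hold for all $\gamma=\beta s$ as above, where $D_\gamma^+$ denotes the closed disc with center $c_\gamma$ and radius $(1+\kappa)r_\gamma$.
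\begin{enumerate}
\item We have $r_\gamma\geq e^{-C|\gamma|}$ and $\sum_{s'\neq s^{-1}}r_{\gamma s'}\leq\theta r_\gamma$.
\item The discs $D_\gamma^+$ for words of a given length are disjoint. Also, $D_\gamma^+\setminus D_\gamma\subset\beta\s F$, and $|(\beta^{-1})'|$ is comparable to $1/r_\gamma$ on $D_\gamma^+$.
\end{enumerate}
\end{lem}
\begin{proof}
Enlarge the $D_s$ slightly to concentric closed discs which are still disjoint. If $\beta\neq1$ ends with the letter $s''$, then the pole of $\beta$ lies in $D_{(s'')^{-1}}$, which is different from $D_s$. Hence $|\beta'|$ varies by a uniformly bounded factor on the enlarged disc around $D_s$. This gives (2). It also shows that $r_{\gamma s'}\geq c\,r_\gamma$, and that the discs $D_{\gamma s'}=\beta(D_{ss'})$ miss a definite proportion of the interval $D_\gamma\cap\RR$. This gives (1).
\end{proof}

The quotient of $\Omega$ by $z\mapsto\bar z$ is a closed disc minus a subset of its boundary, so it is simply connected. Loops in $\Omega$ thus become null-homotopic in $X/\sigma$. By the assumption on the monodromy, $\chi$ is given by a single-valued Frenet curve
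\[
F:\Omega\to G/B,\qquad F(\gamma z)=\rho(\gamma)F(z),
\]
where we now view $\rho$ as a representation of $\Gamma$. All branch points of $F$ are real. After a translation, $F$ meets the big cell, so we have $\nu$ and $u_i$ as in \eqref{Miura}. These functions need not be $\Gamma$-invariant, but they grow in a controlled way, as we explain next.

\begin{dfn}
A holomorphic section of a $\Gamma$-equivariant line bundle on $\Omega$ is {\bf finite} if its $\Gamma$-translates span a finite-dimensional space. Let $\s K$ be the set of meromorphic functions on $\Omega$ which are quotients of two finite sections of the same bundle.
\end{dfn}

Sums, products and Wronskians of finite sections are finite. Lifting the generators of $\Gamma$ to $\SL_2(\CC)$ shows that $z\in\s K$. It follows that $\s K$ is a field and is closed under $d/dz$. Pullbacks under $F$ of sections of $G$-equivariant line bundles on $G/B$ are also finite. Hence the matrix entries of $\Ad\nu^{\pm1}$ lie in $\s K$, and so do the $u_i$.

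\begin{lem}\label{Annuli}
Let $\s S\subset\s K\setminus\{0\}$ be a finite set. There are constants $K,\delta>0$ and a discrete set $Z\subset\Omega$, containing $\infty$ and all zeros and poles of members of $\s S$, with the following properties.
\begin{enumerate}
\item Each $\gamma\s F$ contains at most $K$ points of $Z$, and all zeros and poles of members of $\s S$ have order at most $K$.
\item For each $\gamma\neq1$ there is an annulus
\[
A_\gamma=\{R_\gamma\leq|z-c_\gamma|\leq(1+3\delta)R_\gamma\}\subset D_\gamma^+\setminus D_\gamma ,
\]
at distance at least $\delta r_\gamma$ from $Z$, on which $\big|\log|a|\big|\leq C|\gamma|$ for all $a\in\s S$.
\end{enumerate}
\end{lem}
\begin{proof}
Write each member of $\s S$ as a quotient of finite sections, and let $Z$ consist of $\infty$ and the zeros of these sections. Let $\Theta$ be one of the sections, and put a norm on the span $V$ of its translates. Then $\gamma^*\Theta=m_\gamma\Theta_\gamma$, where $\Theta_\gamma\in V$ is a unit vector, $m_\gamma>0$, and $|\log m_\gamma|\leq C(|\gamma|+1)$.

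The set $\s F$ and the unit sphere of $V$ are compact. By Hurwitz's theorem, a unit vector has a bounded number of zeros in $\s F$, counted with multiplicity. This proves (1). For the same reason, given $\delta'>0$ and a Hermitian metric on the bundle, unit vectors are uniformly bounded above and below at those points of $\s F$ which have spherical distance at least $\delta'$ from their zeros.

Now let $\gamma=\beta s$, and cut $D^+_\gamma\setminus D_\gamma$ into $K+1$ concentric bands of equal width. The interior of one of them misses $Z$, and we take $A_\gamma$ inside its middle third. By Lemma~\ref{Discs}(2), $\beta^{-1}A_\gamma\subset\s F$ stays at a definite distance from $\beta^{-1}Z$. The bounds above, applied to $\beta^*\Theta$, give (2).
\end{proof}

The next lemma is a linear version of the reduction of \cite{DS}. We will use it to correct periods.

\begin{lem}\label{Reduction}
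There are linear differential operators $P:\f n_-\to\f g_{-1}$ and $Q:\f n_-\to\f n_-$, with coefficients in $\s K$, such that every local meromorphic $\f n_-$-valued function $a$ satisfies
\[
\Ad(\nu)a=\Ad(\nu)Pa+\big(\Ad(\nu)Qa\big)' .
\]
\end{lem}
\begin{proof}
Let $f_u:=\sum_iu_if_i$ and $\nabla:=d/dz+\ad f_u$. Since $(\Ad(\nu)b)'=\Ad(\nu)\nabla b$, we need $a=Pa+\nabla Qa$. The element $f_u$ is conjugate to $p_{-1}$ under $H(\s K)$. So for $m\geq1$, the map $\ad f_u:\f g_{-m}\otimes\s K\to\f g_{-m-1}\otimes\s K$ is surjective, and we fix a right inverse. If $a$ has values in $\f g_{-m-1}$, we can thus write $a=[f_u,b]=\nabla b-b'$, where $b$ has values in $\f g_{-m}$. The claim follows by induction on $m$.
\end{proof}

From now on, $\s S$ consists of the $u_i$, the nonzero entries of $\Ad\nu^{\pm1}$, and the nonzero coefficients of $P$ and $Q$. We also fix a compact real interval $I$ of positive length and a bounded neighborhood $U$ of $I$ in $\CC$ whose closure misses $Z$ and the discs $D_s^+$ for $s\in\Sigma$.

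\subsection{Planar domains $\to$ rational curves}\label{Approx}

\begin{prop}\label{Approximation}
For all large $n$ there is a Frenet curve $F_n:\PP^1\to G/B$, unbranched on $U\cup\{\infty\}$, such that:
\begin{enumerate}
\item its coefficients $w_l$ converge uniformly on $I$ to those of $F$ as $n\to\infty$,
\item in the notation of Theorem~\ref{Stability}, $\Lambda\leq e^{Cn}$ and $\varepsilon\leq Cn^3\theta^n$.
\end{enumerate}
\end{prop}

We will approximate the $u_i$ by rational functions and then remove the resulting periods by varying finitely many parameters. This strategy goes back to Gunning and Narasimhan \cite{GN}, cf. also \cite{AF}. The work here lies in bounding the degrees while the number of holes grows exponentially.

Let $W_n$ be the set of words of length $n$, and call a quantity {\bf moderate} if its norm is at most $e^{Cn^2}$. For $j\in W_n$, let $O_j^-$ and $O_j^+$ be the circles in $A_j$ with center $c_j$ and radii $(1+\delta)R_j$ and $(1+2\delta)R_j$. Define compact subsets of $\PP^1$ by
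\[
\Omega_n:=\{|z-c_j|\geq R_j\text{ for all }j\in W_n\},\qquad \Omega_n^+:=\{|z-c_j|\geq(1+2\delta)R_j\text{ for all }j\in W_n\}.
\]
Note that $U\subset\Omega_n^+$ and $\Omega_n\subset\bigcup_{|\gamma|<n}\gamma\s F$. Set $Z_n:=Z\cap\Omega_n$.

For each $\gamma$ with $|\gamma|<n$, choose a word $j(\gamma)\in W_n$ which begins with $\gamma$. For each finite point $p\in Z_n$, choose $\gamma_p$ with $|\gamma_p|<n$ and $p\in\gamma_p\s F$. Define
\[
\Pi(z):=(z-c_{j(1)})^{-k}\prod_{p\in Z_n\setminus\{\infty\}}\left(\frac{z-p}{z-c_{j(\gamma_p)}}\right)^k ,
\]
where $k$ is a large integer which does not depend on $n$ and will be fixed below. The function $\Pi$ vanishes to order $k$ on $Z_n$ and nowhere else. Its poles lie among the $c_j$. They have order at most $Cn$, because a word $j$ has only $n$ proper prefixes, including the empty one.

Since $Z_n$ has at most $e^{Cn}$ points and $r_j\geq e^{-Cn}$, we can find a number $d_n\geq e^{-Cn}$ with $d_n\leq\min(1,r_j/4)$ for all $j\in W_n$, and real numbers $x_j$ with $|x_j-c_j|\leq r_j/2$, such that each $x_j$ has distance at least $2d_n$ from $c_j$ and from the real parts of all finite points of $Z_n$.

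Fix $y_0$ so that the line $\im z=y_0$ lies at least $2$ above the discs $D_s^+$ and the finite points of $Z$. Fix $j_0\in W_n$. For $j\neq j_0$, let $\Upsilon_j$ be the path which goes vertically from $x_{j_0}$ up to height $y_0$, then horizontally, and then vertically down to $x_j$. Since all our discs are centered on $\RR$, it meets no disc $D_{j'}^+$ with $j'\in W_n\setminus\{j,j_0\}$.

\begin{lem}\label{Product}
$\Pi$ and $1/\Pi$ are moderate on the annuli $A_j$ and on the $d_n$-neighborhoods of the paths $\Upsilon_j$.
\end{lem}
\begin{proof}
Let $z$ lie in one of these sets. Then $|z|\leq C$, and $z$ has distance at least $e^{-Cn}$ from $Z_n$ and from the centers $c_j$. Moreover, there is a $j\in W_n$ such that $z\notin D_\beta^+$ whenever $1\leq|\beta|\leq n$ and $\beta$ is not a prefix of $j$. For $z\in A_j$, this follows from Lemma~\ref{Discs}(2). Near the vertical segment over $x_j$, it follows from $\re z\in D_j$. Near the horizontal segment, any $j$ will do.

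There are at most $Cn$ points $p$ for which $\gamma_p$ is a prefix of $j$. Each of them changes $\log|\Pi(z)|$ by at most $Cn$, and so does the first factor of $\Pi$.

Every other $\gamma_p$ has a shortest prefix $\beta$ which is not a prefix of $j$, and there are at most $Cn$ such words $\beta$. Both $p$ and $c_{j(\gamma_p)}$ lie in $D_{\gamma_p}\subset D_\beta$, so
\[
\left|\log\left|\frac{z-p}{z-c_{j(\gamma_p)}}\right|\right|\leq\frac{2r_{\gamma_p}}{\dist(z,D_\beta)}\leq\frac{2r_{\gamma_p}}{\kappa r_\beta}.
\]
By Lemma~\ref{Discs}(1), the radii of all words which begin with $\beta$ add up to at most $r_\beta/(1-\theta)$. Each $\beta$ therefore changes $\log|\Pi(z)|$ by a bounded amount.
\end{proof}

\begin{lem}\label{Forms}
For each $j\in W_n\setminus\{j_0\}$ there is a function $\omega_j$, holomorphic near $\Omega_n$ and vanishing to order at least $k-1$ on $Z_n$, such that for $j'\in W_n\setminus\{j_0\}$,
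\[
\oint_{O_{j'}^+}\omega_j\,dz=\begin{cases}1&\text{if }j'=j,\\0&\text{otherwise.}\end{cases}
\]
Moreover, $\omega_j$ and its derivatives up to any fixed order are moderate on the circles $O_{j'}^\pm$ for all $j'\in W_n$.
\end{lem}
\begin{proof}
Away from $\Upsilon_j$, set
\[
\Psi_j(z):=\frac{\Pi(z)}{2\pi\sqrt{-1}}\int_{\Upsilon_j}\frac{d\zeta}{\Pi(\zeta)(\zeta-z)} .
\]
This function vanishes to order at least $k$ on $Z_n$, and it jumps by $\pm1$ across $\Upsilon_j$. So $\omega_j:=\pm\Psi_j'$ is holomorphic near $\Omega_n$, and for one choice of sign it has the required periods.

By Lemma~\ref{Product}, $\Psi_j(z)$ is moderate if $z$ lies in one of the annuli and has distance at least $d_n/2$ from $\Upsilon_j$. If $z$ is closer, we first push the path out to the circle of radius $d_n/2$ around $z$, which changes $\Psi_j(z)$ by at most $1$. The local branches of $\Psi_j$ are thus moderate on the annuli, and Cauchy's estimates give the last claim.
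\end{proof}

Finally, we define an approximation operator, which is a form of Hermite's interpolation formula. Let $a$ be meromorphic near $\Omega_n$ and holomorphic on the annuli $A_j$. Let $\Tail_j(a)$ be the part of the Laurent series of $a/\Pi$ on $A_j$ which consists of the powers $(z-c_j)^{-m}$ with $m>n^3$. Set
\[
\s A(a):=a-\Pi\sum_{j\in W_n}\Tail_j(a).
\]

\begin{lem}\label{Hermite}
The operator $\s A$ is linear, and it has the following properties.
\begin{enumerate}
\item $\s A(a)$ extends to a rational function. Its only possible pole inside $O_j^+$ is $c_j$, with order at most $n^3+Cn$.
\item $\s A(a)-a$ is holomorphic on $\Omega_n^+$ and vanishes to order at least $k$ on $Z_n$.
\item If $a$ is moderate on all the $O_j^-$, then $|\s A(a)-a|\leq e^{-cn^3}$ on all the $O_j^+$ for large $n$.
\end{enumerate}
\end{lem}
\begin{proof}
Subtract from $a/\Pi$ the full negative parts of its Laurent series on all the $A_j$. The result extends holomorphically across the holes of $\Omega_n$, so it is rational. This gives (1). Each $\Tail_j(a)$ is holomorphic outside $O_j^-$, including at $\infty$, which gives (2). On $\Omega_n^+$, Cauchy's estimates give
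\[
|\Tail_j(a)|\leq C\left(\frac{1+\delta}{1+2\delta}\right)^{n^3}\max_{O_j^-}|a/\Pi| .
\]
Now (3) follows from Lemma~\ref{Product}, since $\#W_n\leq e^{Cn}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Approximation}]
Set $\tau:=\exp(-n^{5/2})$. Let $\s B$ be the compact convex set of tuples $\mathbf t=(t_j)_{j\in W_n\setminus\{j_0\}}$ of elements of $\f n_-$ with $\|t_j\|\leq\tau$. For $\mathbf t\in\s B$, define functions $\eta_i$, rational functions $\wt u_i$, and an $\f n_-$-valued function $\xi$ by
\[
\sum_i\eta_if_i:=P\Big(\Ad(\nu^{-1})\sum_{j\neq j_0}\omega_jt_j\Big),\qquad \wt u_i:=\s A(u_i+\eta_i),\qquad \xi:=\Ad(\nu)\sum_i(\wt u_i-u_i)f_i .
\]

By Lemmas~\ref{Annuli}(1), \ref{Forms} and \ref{Hermite}(2), $\wt u_i-u_i$ vanishes to order at least $k-C$ on $Z_n$, where this $C$ depends only on $K$ and the order of $P$. We now fix $k$ so large that the functions $\wt u_i/u_i-1$ and the form $\xi\,dz$ are holomorphic on $\Omega_n^+$, including at $\infty$.

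By Lemmas~\ref{Annuli}(2) and \ref{Forms}, $\eta_i/\tau$ is moderate on the circles $O_j^\pm$. Lemma~\ref{Hermite}(3) then shows that $\xi/\tau$ and $(\wt u_i/u_i-1)/\tau$ are moderate on the circles $O_j^+$. The maximum principle gives
\begin{equation}\label{Close}
|\wt u_i/u_i-1|\leq e^{Cn^2}\tau\qquad\text{on }\Omega_n^+,
\end{equation}
and this bound tends to $0$.

We next choose $\mathbf t$. For $j\neq j_0$, solve $m^{-1}m'=\xi$ once around $O_j^+$, starting with $m=1$ at a fixed base point. Let $\Per_j(\mathbf t)\in\f n_-$ be the logarithm of the final value. It depends continuously on $\mathbf t$, and it differs from $\oint_{O_j^+}\xi\,dz$ by at most $e^{Cn^2}\tau^2$. By Lemmas~\ref{Reduction} and \ref{Forms},
\[
\oint_{O_j^+}\Ad(\nu)\sum_i\eta_if_i\,dz=\sum_{j'\neq j_0}t_{j'}\oint_{O_j^+}\omega_{j'}\,dz=t_j .
\]
Using Lemma~\ref{Hermite}(3) again, we find for large $n$ that
\[
\|\Per_j(\mathbf t)-t_j\|\leq e^{Cn^2}\big(\tau^2+e^{-cn^3}\big)\leq\tau .
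\]
So $\mathbf t\mapsto(t_j-\Per_j(\mathbf t))_j$ maps $\s B$ to itself. Brouwer's fixed point theorem gives a $\mathbf t$ for which all the $\Per_j(\mathbf t)$ vanish, and we fix this $\mathbf t$.

The group $\pi_1(\Omega_n^+)$ is generated by conjugates of the loops $O_j^+$ with $j\neq j_0$. Hence $m^{-1}m'=\xi$ has a single-valued holomorphic solution $m:\Omega_n^+\to N_-$. The meromorphic map $\wt\nu:=m\nu$ satisfies
\[
\wt\nu^{-1}\wt\nu'=\sum_i\wt u_if_i .
\]
Inside $O_j^+$, the right-hand side can have a pole only at $c_j$, so $\wt\nu$ extends to the punctured disc as a single-valued solution. Since $N_-$ is unipotent, the entries of $\wt\nu$ are obtained by successive integrations. A single-valued primitive of a meromorphic function is meromorphic, so $\wt\nu$ is meromorphic on all of $\PP^1$. We set $F_n:=\wt\nu B$.

Claim (1) follows from \eqref{Close} and the Miura transformation. By \eqref{Close} and Lemma~\ref{Weights}, $F_n$ and $F$ have the same weights at all points of $\Omega_n^+$. So $F_n$ is unbranched on $U\cup\{\infty\}$, its branch points in $\Omega_n^+$ are real, and the norms of their weights add up to at most $e^{Cn}$.

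It remains to consider the points inside the circles $O_j^+$. By \eqref{Close}, $\wt u_i$ and $u_i$ have the same winding number along $O_j^+$. This number is the slope, as a function of $\log R$, of the mean of $\log|u_i|$ over the circle $|z-c_j|=R$ in $A_j$. By Lemma~\ref{Annuli}(2), it has modulus at most $Cn$. Lemma~\ref{Hermite}(1) and the argument principle now show that $\wt u_i$ has at most $Cn^3$ zeros and poles inside $O_j^+$, counted with multiplicity.

By Lemma~\ref{Weights}, the norms of the weights of $F_n$ inside $O_j^+$ therefore add up to at most $Cn^3$. These points lie within $(1+\kappa)r_j$ of the real axis. Hence $\Lambda\leq e^{Cn}$, and Lemma~\ref{Discs}(1) gives
\[
\varepsilon\leq Cn^3\sum_{j\in W_n}r_j\leq Cn^3\theta^n .\qedhere
\]
\end{proof}

The main theorem now follows by passing to the limit.

\begin{thm}\label{MainThm}
Under the assumptions of Theorem~\ref{MainIntro}, $\chi$ is real.
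\end{thm}
\begin{proof}
If $g=0$, then $X=\PP^1$ with its standard real structure, and we may assume that $\infty$ is unbranched. Theorem~\ref{Stability} then applies with $\varepsilon=0$.

If $g\geq1$, we apply Theorem~\ref{Stability} to the curves $F_n$ of Proposition~\ref{Approximation}. Their coefficients $w_1$ are uniformly bounded on $I$, so the imaginary parts of their coefficients $w_l$ are at most $Cn^{3+A}\theta^n$ on $I$. Letting $n\to\infty$, we see that the coefficients of $F$ are real on $I$.
\end{proof}

\subsection{More general conditions along the ovals}\label{GeneralBoundary}

\begin{proof}[Proof of Theorem~\ref{MainExtended}]
View $X/\sigma$ as an orbifold whose boundary circles are mirrors. Its orbifold fundamental group is $\pi_1^\sigma(X)$, and $\pi_1(X/\sigma)$ is the quotient by the subgroup generated by all reflections. So if every oval is plain, Theorem~\ref{MainThm} applies.

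Otherwise, glue two copies of $X/\sigma$ along the ovals which are not plain. The result is a connected surface with nonempty boundary, and it is an orbifold double cover of $X/\sigma$. Its complex double is a real curve $(X',\sigma')$ with an unramified covering $X'\to X$ that commutes with the involutions. The real locus of $X'$ is the preimage of the plain ovals, so all reflections in $\pi_1^{\sigma'}(X')$ map to $1\in G$. The pullback of $\chi$ to $X'$ thus satisfies the assumptions of Theorem~\ref{MainThm}, and it is real. Since reality can be checked on a real interval, $\chi$ is real.
\end{proof}

\section{Applications: Real monodromy, spherical metrics, and flag varieties}

\subsection{Real monodromy}

\begin{cor}\label{RealMonodromy}
Under the assumptions of Theorem~\ref{MainIntro}, $\rho$ is conjugate to a representation with values in $G(\RR)$.
\end{cor}
\begin{proof}
We may assume $g\geq1$. By Theorem~\ref{MainThm}, after a translation we have $F(\bar z)=\overline{F(z)}$ on $\Omega$. Each $\gamma\in\Gamma$ commutes with $z\mapsto\bar z$, so $\overline{\rho(\gamma)}F=\rho(\gamma)F$. No nontrivial element of $G$ fixes $F$, so $\overline{\rho(\gamma)}=\rho(\gamma)$.
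\end{proof}

Thus a representation of the free group $\pi_1(X/\sigma)$ whose adjoint character takes a non-real value is never the monodromy of an oper on $X$, no matter how many real branch points we allow.

\begin{eg}\label{GenusOne}
Let $q$ be real with $0<|q|<1$, and let $F:\CC^*\to G/B$ be a Frenet curve with real branch points such that $F(qz)=aF(z)$ for some $a\in G$. Then $F$ defines a branched oper on $X=\CC^*/q^{\mathbb Z}$ which satisfies our assumptions, so $a$ is conjugate into $G(\RR)$. For $G=\PGL_2$, multiplication by a number $a\in\CC^*$ is conjugate into $\PGL_2(\RR)$ only if $a+a^{-1}$ is real. This gives the example from the introduction.
\end{eg}

\subsection{Spherical metrics}
Consider a conformal metric of curvature $1$ on $X$ whose cone angles are integer multiples of $2\pi$. Its developing map is a branched $\PGL_2$-oper with monodromy in $\operatorname{PSU}(2)$.

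\begin{cor}
Suppose that $X$ has a real point, that all cone points are real, and that the monodromy of the metric factors through $\pi_1(X/\sigma)$. Then the monodromy preserves a pair of points of the sphere.
\end{cor}
\begin{proof}
By Corollary~\ref{RealMonodromy}, the monodromy group is conjugate to a relatively compact subgroup of $\PGL_2(\RR)$. Such a group fixes a point of the hyperbolic plane, i.e., it preserves a pair of complex conjugate points.
\end{proof}

\subsection{Curves in flag varieties}
Finally, we record the case of trivial monodromy.

\begin{cor}
Let $(X,\sigma)$ be a real curve with a real point, and let $F:X\to G/B$ be a Frenet curve with only real branch points. Then some translate of $F$ satisfies $F\circ\sigma=\overline F$.
\end{cor}

For $G=\PGL_{n+1}$, Frenet curves are the curves of osculating flags of nondegenerate maps $X\to\PP^n$, and branch points are the ramification points of the corresponding linear series. Taking $n=1$, we obtain the statement conjectured in \cite{ESS}.

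\appendix

\section{A Markov inequality for holomorphic functions}

Lemma~\ref{Moments} used the following standard consequence of theorems of Bernstein and Markov.

\begin{lem}\label{Markov}
Let $I$ be a compact real interval of positive length, and let $U'$ be a neighborhood of $I$ in $\CC$. Let $\Phi$ be a holomorphic map from $(U')^m$ to a Hilbert space. Suppose that $\|\Phi\|\leq C_0\Lambda^m$ on $(U')^m$ and $\|\Phi\|\leq M$ on $I^m$, where $\Lambda\geq3$ and $M\geq1$. Then
\[
\|\partial_1^{d_1}\cdots\partial_m^{d_m}\Phi\|\leq C(\log\Lambda)^{2(d_1+\cdots+d_m)}M\qquad\text{on }I^m,
\]
where $C$ depends only on $I$, $U'$, $C_0$, $m$ and the $d_i$.
\end{lem}
\begin{proof}
Pairing with unit vectors, we may assume that $\Phi$ is scalar. Fix all variables but the first at points of $I$. There are a neighborhood $U''$ of $I$ and a number $q<1$, depending only on $I$ and $U'$, such that truncating the Chebyshev series of $\Phi$ in degree $e$ gives a polynomial $p$ with $|\Phi-p|\leq Cq^e\Lambda^m$ on $U''$.

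We can thus choose $e\leq C\log\Lambda$ so that $|\Phi-p|\leq1$ on $U''$. Then $|p|\leq2M$ on $I$, and Markov's inequality gives $|\partial^{d_1}p|\leq Ce^{2d_1}M$ on $I$. Cauchy's estimates give $|\partial^{d_1}(\Phi-p)|\leq C$ on $I$. This proves the claim for $\partial_1^{d_1}\Phi$. That function is again bounded by $C\Lambda^m$ on a smaller neighborhood of $I^m$, so we can repeat the argument for each remaining variable.
\end{proof}

\begin{thebibliography}{DEISS}

\bibitem[AF]{AF} A. Alarc\'on and F. Forstneri\v{c}, \emph{Null curves and directed immersions of open Riemann surfaces}, Invent. Math. \textbf{196} (2014), 733--771.

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Opers}, arXiv:math/0501398.

\bibitem[Bu]{Bu} W. Burnside, \emph{On a class of automorphic functions}, Proc. London Math. Soc. \textbf{23} (1891), 49--88.

\bibitem[DEISS]{DEISS} A. Degtyarev, T. Ekedahl, I. Itenberg, B. Shapiro, and M. Shapiro, \emph{On total reality of meromorphic functions}, Ann. Inst. Fourier \textbf{57} (2007), 2015--2030.

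\bibitem[DS]{DS} V. Drinfeld and V. Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. \textbf{30} (1985), 1975--2036.

\bibitem[EFK]{EFK} P. Etingof, E. Frenkel, and D. Kazhdan, \emph{A general framework and examples of the analytic Langlands correspondence}, Pure Appl. Math. Q. \textbf{20} (2024), 307--426.

\bibitem[EG]{EG} A. Eremenko and A. Gabrielov, \emph{Rational functions with real critical points and the B. and M. Shapiro conjecture in real enumerative geometry}, Ann. of Math. (2) \textbf{155} (2002), 105--129.

\bibitem[ESS]{ESS} T. Ekedahl, B. Shapiro, and M. Shapiro, \emph{First steps towards total reality of meromorphic functions}, Mosc. Math. J. \textbf{6} (2006), 95--106.

\bibitem[Fa]{Fa} G. Faltings, \emph{Real projective structures on Riemann surfaces}, Compositio Math. \textbf{48} (1983), 223--269.

\bibitem[FF]{FF} B. Feigin and E. Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A \textbf{7}, Suppl. 1A (1992), 197--215.

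\bibitem[FFRe]{FFRe} B. Feigin, E. Frenkel, and N. Reshetikhin, \emph{Gaudin model, Bethe ansatz and critical level}, Comm. Math. Phys. \textbf{166} (1994), 27--62.

\bibitem[FFRy]{FFRy} B. Feigin, E. Frenkel, and L. Rybnikov, \emph{Opers with irregular singularity and spectra of the shift of argument subalgebra}, Duke Math. J. \textbf{155} (2010), 337--363.

\bibitem[Fr]{Fr} E. Frenkel, \emph{Langlands correspondence for loop groups}, Cambridge Studies in Advanced Mathematics, vol. 103, Cambridge University Press, 2007.

\bibitem[GN]{GN} R. C. Gunning and R. Narasimhan, \emph{Immersion of open Riemann surfaces}, Math. Ann. \textbf{174} (1967), 103--108.

\bibitem[GW]{GW} D. Gaiotto and E. Witten, \emph{Gauge theory and the analytic form of the geometric Langlands program}, Ann. Henri Poincar\'e \textbf{25} (2024), 557--671.

\bibitem[LP]{LP} J. Levinson and K. Purbhoo, \emph{A topological proof of the Shapiro--Shapiro conjecture}, Invent. Math. \textbf{226} (2021), 521--578.

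\bibitem[MTV]{MTV} E. Mukhin, V. Tarasov, and A. Varchenko, \emph{The B. and M. Shapiro conjecture in real algebraic geometry and the Bethe ansatz}, Ann. of Math. (2) \textbf{170} (2009), 863--881.

\bibitem[Ne]{Ne} E. Nelson, \emph{Analytic vectors}, Ann. of Math. (2) \textbf{70} (1959), 572--615.

\bibitem[Ry1]{Ry1} L. Rybnikov, \emph{Uniqueness of higher Gaudin Hamiltonians}, Rep. Math. Phys. \textbf{61} (2008), 247--252.

\bibitem[Ry2]{Ry2} L. Rybnikov, \emph{A proof of the Gaudin Bethe Ansatz conjecture}, Int. Math. Res. Not. IMRN (2020), no.~22, 8766--8785.

\bibitem[Si]{Si} R. J. Sibner, \emph{Uniformization of symmetric Riemann surfaces by Schottky groups}, Trans. Amer. Math. Soc. \textbf{116} (1965), 79--85.

\bibitem[TR]{TR} \emph{Total reality of meromorphic functions in positive genus}, preprint, arXiv:2612.44853.

\end{thebibliography}

\end{document}
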